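\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\oF}{\overline{F}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Integral modular equalities]{Integral modular equalities and the fundamental group of the compactified Milnor fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the fundamental group of a smooth compactification of the Milnor fiber, for every complex reflection arrangement of rank at least $3$. It is trivial, or $\Z^2$, or a surface group of genus $3$, or a central extension of $\Z^4$ by a finite cyclic group. We prove that this group is trivial for an arbitrary complex arrangement of rank at least $5$, and that the bound $5$ is optimal. For both classes, we deduce that the first integral homology of the Milnor fiber is torsion-free, and that the equalities between monodromy multiplicities and Aomoto--Betti numbers lift to the integers.
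\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

\subsection{The Milnor fiber and its monodromy}

Let $\A$ be a central arrangement of $n$ hyperplanes in $\C^l$, with reduced defining polynomial $f$, complement $M_\A$ and Milnor fiber $F_\A=f^{-1}(1)$. The scalar $\exp(2\pi\sqrt{-1}/n)$ defines the monodromy $h\colon F_\A\to F_\A$, which turns $H_1(F_\A,\Z)$ into a module over $\Z[t]$. Over the rationals, this module is a direct sum of the modules $(\Q[t]/\Phi_d)^{e_d(\A)}$, where $\Phi_d$ is the cyclotomic polynomial of order $d$.

Two basic problems are to compute the numbers $e_d(\A)$ from the intersection lattice, and to describe the torsion of $H_1(F_\A,\Z)$; see \cite{PS, DS}. Papadima and Suciu \cite{PS} proposed an answer to the first one in terms of the {\em Aomoto--Betti numbers}. For a prime $p$, the number $\beta_p(\A)$ is the dimension of the first cohomology of the complex $H^\bullet(M_\A,\FF_p)$, whose differential is multiplication by the class taking the value $1$ on all meridians.

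\subsection{Modular equalities}

M\u acinic, Papadima and Popescu \cite{MPP} proved that $e_p(\A)=\beta_p(\A)$ for all primes $p$, when $\A$ is a complex reflection arrangement. The other numbers $e_d$ of these arrangements were found by Dimca \cite{Di} and by Dimca and Sticlaru \cite{DiS}. More recently, Xie, Yu and Zheng \cite{XYZ} showed that $e_d(\A)=0$ for $d\ge 6$, for every arrangement of rank at least $3$.

These results concern rational homology. Over $\Z$, there are criteria for the absence of torsion, which require a hyperplane along which the relevant multiplicities are prime to $n$; see \cite{Xi} and the work of Williams and of Liu and Xie described there. On the other hand, Yoshinaga \cite{Yo} found an arrangement of rank $3$ with $e_2\ne\beta_2$ and with $2$-torsion in $H_1(F_\A,\Z)$. Our first result lifts the modular equalities to $\Z$, and removes the reflection hypothesis from rank $5$ on.

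\begin{theorem}
\label{thm:a}
Let $\A$ be a complex reflection arrangement of rank at least $3$, or an arbitrary arrangement of rank at least $5$. Then $\beta_p(\A)=0$ for $p>3$, and there is an exact sequence of $\Z[t]$-modules
\[
0\to \big(\Z[t]/\Phi_3\big)^{\beta_3(\A)}\oplus\big(\Z[t]/\Phi_2\Phi_4\big)^{\beta_2(\A)}\to H_1(F_\A,\Z)\to \big(\Z[t]/\Phi_1\big)^{n-1}\to 0 .
\]
In particular, $H_1(F_\A,\Z)$ is free abelian, of rank $n-1+2\beta_3(\A)+3\beta_2(\A)$.
\end{theorem}

Tensoring with $\Q$, one recovers the monodromy computations of \cite{MPP, Di, DiS}. Our proof does not use them.

\subsection{The compactified Milnor fiber}

We obtain Theorem \ref{thm:a} by abelianizing two statements about fundamental groups. Let $\oF_\A$ be a smooth projective compactification of $F_\A$. By birational invariance, the group
\[
\Pi(\A)=\pi_1(\oF_\A)
\]
depends only on $\A$. Together with the monodromy action, it determines $e_d(\A)$ for all $d>1$ and $\beta_p(\A)$ for all $p$; see \S\ref{ss:hom}.

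\begin{theorem}
\label{thm:b}
If $\A$ is an arbitrary arrangement of rank at least $5$, then $\oF_\A$ is simply connected.
\end{theorem}

For reflection arrangements we follow the notation of \cite{OT}. Thus $\A(m,m,l)$ is defined by $\prod_{i<j}(z_i^m-z_j^m)$, and $\A(m,1,l)$, for $m\ge2$, is obtained from it by adding the coordinate hyperplanes.

\begin{theorem}
\label{thm:c}
Let $\A$ be a complex reflection arrangement of rank at least $3$. Then $\Pi(\A)$ is trivial, except in the following cases.
\begin{enumerate}
\item\label{c1} For the Hessian arrangement $\A(G_{25})$, it is the fundamental group of a closed orientable surface of genus $3$.
\item\label{c2} It is $\Z^2$ for $\A(m,m,3)$ with $3\nmid m$, for $\A(m,1,3)$ with $m\equiv1 \pmod 3$, and for $\A(m,m,4)$.
\item\label{c3} For $\A(3k,3k,3)$, it has generators $a_1,b_1,a_2,b_2,\delta$ and defining relations
\[
[a_1,b_1]=\delta,\qquad [a_2,b_2]=\delta^3,\qquad \delta^k=1,
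\]
with all other pairs of generators commuting.
\end{enumerate}
\end{theorem}

The arrangements $\A(m,m,4)$ show that the rank bound in Theorem \ref{thm:b} is optimal. The groups in Part \eqref{c3} are pairwise non-isomorphic, although all of them have abelianization $\Z^4$.

By Yoshinaga's example, Theorem \ref{thm:a} does not extend to all arrangements of rank $3$. We do not know whether it extends to all arrangements of rank $4$, nor whether the $\A(m,m,4)$ are the only ones of that rank with $\Pi\neq1$.

\subsection{Methods}

In Section \ref{sec:group} we present $\Pi(\A)$ by means of local relations in $\pi_1(M_\A)$. The main criterion of Section \ref{sec:crit} comes from Nori's weak Lefschetz theorem \cite{No}. It is a non-abelian counterpart of the Hodge index criterion of \cite{XYZ}.

Theorem \ref{thm:b} is proved in Section \ref{sec:five}, by arguments of Sylvester--Gallai type. We borrow three ideas from that subject. The first is Kelly's use of Hirzebruch's inequality after a projection \cite{Ke}. The second is the ordering by real parts in Cohen's proof \cite{Co} of a theorem of Kelly and Nwankpa. The third is to put a configuration of vectors in balanced position, as in the work of Dvir, Saraf and Wigderson \cite{DSW} and of de Borbon and Panov \cite{BP}. Reflection arrangements are treated in Section \ref{sec:refl}.

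\section{The fundamental group of the compactified Milnor fiber}
\label{sec:group}

\subsection{Local relations}

An {\em $r$-flat} is an intersection $X$ of hyperplanes of $\A$ having codimension $r\ge1$. We write $\A_X$ for the set of hyperplanes containing $X$, and $m_X=|\A_X|$. A small ball around a general point of $X$ gives a homomorphism $\pi_1(M_{\A_X})\to\pi_1(M_\A)$, well defined up to conjugation. Let $z_X\in\pi_1(M_{\A_X})$ be the central element given by an orbit of the unit circle of scalars.

A {\em meridian} is any conjugate of a small positive loop around a hyperplane. The homomorphism $\deg=f_*\colon\pi_1(M_\A)\to\Z$ has kernel $\pi_1(F_\A)$. It sends meridians to $1$ and $z_X$ to $m_X$.

\begin{definition}
The group $\Gamma(\A)$ is the quotient of $\pi_1(M_\A)$ by the relations
\begin{equation}
\label{eq:rel}
z_X=x^{m_X},
\end{equation}
where $X$ is a flat and $x$ is a meridian in $\pi_1(M_{\A_X})$.
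\end{definition}

The degree descends to $\Gamma(\A)$. Taking for $X$ the intersection of all hyperplanes, we see that all meridians have the same $n$-th power in $\Gamma(\A)$.

\subsection{Filling in the boundary}

We use the following standard fact; compare \cite{Ar}.

\begin{lemma}
\label{lem:fill}
Let $U$ be the complement of a simple normal crossing divisor in a smooth projective variety $W$, and let $U'\to U$ be a connected finite Galois cover. The fundamental group of a smooth compactification $\overline{U'}$ is the quotient of $\pi_1(U')$ by the subgroup generated by its intersections with all conjugates of the images in $\pi_1(U)$ of the local fundamental groups at points of $W\setminus U$.
\end{lemma}

\begin{proof}
We may assume that $\overline{U'}$ maps to $W$. The kernel of the surjection $\pi_1(U')\to\pi_1(\overline{U'})$ is generated by loops around boundary divisors, and these lie in local groups.

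Conversely, a local group is generated by commuting loops $\gamma_1,\dots,\gamma_r$. A product $\prod\gamma_i^{a_i}$ with all $a_i\ge0$ bounds a holomorphic disc in $W$ which lies in $U$ away from its center. If the product belongs to $\pi_1(U')$, the punctured disc lifts to $U'$, and every lift extends to $\overline{U'}$. Since the cover is finite, every element of the local group lying in $\pi_1(U')$ is a quotient of two such products.
\end{proof}

\begin{prop}
\label{prop:pi}
We have $\Pi(\A)=\ker(\deg\colon\Gamma(\A)\to\Z)$. If $d$ divides $n$ and all meridians have the same $d$-th power in $\Gamma(\A)$, this group is also the fundamental group of a smooth compactification of $F_\A/\langle h^d\rangle$.
\end{prop}

\begin{proof}
We may assume that $\A$ is essential. Put $U=M_\A/\C^\times$. For $d\mid n$, the variety $F_\A/\langle h^d\rangle$ is the cover of $U$ defined by the degree modulo $d$. Let $W$ be the wonderful compactification of $U$ obtained by blowing up all flats \cite{DP}.

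Every local group of $W$ is contained in the local group of a complete flag of flats $X_1\supset\dots\supset X_{l-1}$. The latter is generated by the commuting elements $z_{X_i}$, and $x=z_{X_1}$ is a meridian. Its elements of degree divisible by $d$ form the subgroup generated by $x^d$ and the $z_{X_i}x^{-m_{X_i}}$. By Lemma \ref{lem:fill}, the compactified cover has fundamental group
\[
\ker\big(\Gamma(\A)/\langle x^d: x \text{ a meridian}\rangle\to\Z/d\Z\big).
\]
If all the $x^d$ coincide, we are dividing by one central element of degree $d$, and this kernel is isomorphic to $\ker(\deg)$. This applies in particular to $d=n$.
\end{proof}

\subsection{Back to homology}
\label{ss:hom}

The monodromy acts on $H_1(F_\A,\Z)$ and on $\overline H=H_1(\oF_\A,\Z)$ as conjugation by an element of degree $1$.

\begin{prop}
\label{prop:hom}
For an arbitrary arrangement $\A$, the following hold.
\begin{enumerate}
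\item\label{h1} $\beta_p(\A)=\dim_{\FF_p}\overline H/(p,t-1)\overline H$, for all primes $p$.
\item\label{h2} There is an exact sequence $\overline H\to H_1(F_\A,\Z)\to\Z^{n-1}\to0$ of $\Z[t]$-modules, with trivial action on $\Z^{n-1}$, in which the first map has finite kernel.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop:pi}, the abelianization of $\Gamma(\A)$ is $\Z\oplus\overline H/(t-1)\overline H$. A homomorphism from $\Gamma(\A)$ to an abelian group is a family $(\eta_H)_{H\in\A}$ such that $\sum_{K\in\A_X}(\eta_K-\eta_H)=0$ whenever $H\in\A_X$. The equations for $2$-flats imply all the others, by summation. Over $\FF_p$, they describe the $1$-cocycles of the Aomoto complex \cite[Lemma 3.1]{PS}, which form a space of dimension $\beta_p(\A)+1$. This proves Part \eqref{h1}. Over $\Q$, they force $\eta$ to be constant. Hence $t-1$ has finite cokernel on $\overline H$, and therefore finite kernel.

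The kernel of $H_1(F_\A,\Z)\to\overline H$ is generated by the conjugates of the elements $z_Xx^{-m_X}$. Each of these commutes with a meridian, so $t$ acts trivially on that kernel. Thus $t-1$ induces a map $\overline H\to H_1(F_\A,\Z)$. Its cokernel is $\Z^{n-1}$, by the Wang sequence. Its kernel is finite, since its composite with the projection to $\overline H$ is $t-1$.
\end{proof}

\section{Triviality criteria}
\label{sec:crit}

\subsection{Active flats}

A {\em graded quotient} of $\Gamma(\A)$ is a quotient group $G$ to which the degree descends. For a flat $X$, let $G_X\subseteq G$ be the image of $\pi_1(M_{\A_X})$. This is a graded quotient of $\Gamma(\A_X)$. We use the same letter for a meridian and for its image in $G$.

\begin{definition}
The flat $X$ is {\em inactive} (for $G$) if all meridians of $\A_X$ have the same image in $G_X$, that is, if $G_X\cong\Z$. Otherwise, it is {\em active}.
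\end{definition}

A flat contained in an active flat is active. If $\A$ has rank at least $3$ and $\A'$ is a general $3$-dimensional section, then $G$ is also a graded quotient of $\Gamma(\A')$, by the Zariski--Lefschetz theorem, and it has the same active $2$-flats. We view arrangements in $\C^3$ as line arrangements in $\PP^2$, and call their $2$-flats {\em points}.

For a $2$-flat $X$, a {\em standard system} is a generating set of $\pi_1(M_{\A_X})$ consisting of one meridian for each hyperplane, with product $z_X$ in some order.

\begin{lemma}
\label{lem:elem}
Let $G$ be a graded quotient of $\Gamma(\A)$, and let $X$ be a $2$-flat.
\begin{enumerate}
\item\label{e1} If all members of a standard system for $X$, except possibly one, have the same image in $G$, then $X$ is inactive. In particular, this holds if $m_X=2$.
\item\label{e2} If $m_X$ is prime to $n$, then $X$ is inactive.
\item\label{e3} If $\A$ is a product of two non-empty arrangements, then $G\cong\Z$.
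\end{enumerate}
\end{lemma}

\begin{proof}
In Part \eqref{e1}, let $x$ be the common image. The product of the system is $x^{m_X}$, by \eqref{eq:rel}, so the remaining member equals $x$ too. In Part \eqref{e2}, the meridians in $G_X$ have the same $m_X$-th power and the same $n$-th power. In Part \eqref{e3}, any two meridians from different factors form a standard system for a flat of multiplicity $2$.
\end{proof}

\begin{lemma}
\label{lem:fiber}
Let $\A$ be essential in $\C^3$, let $G$ be a graded quotient of $\Gamma(\A)$, and let $X$ be a $2$-flat. Let $\Lambda\subset\C^3$ be a general affine line parallel to $X$. If $\pi_1(\Lambda\cap M_\A)$ is generated by meridians having the same image $x\in G$, then $G\cong\Z$.
\end{lemma}

\begin{proof}
The projection $M_\A\to\C^3/X$ is a fiber bundle over a Zariski open set, with fiber $\Lambda\cap M_\A$. Hence $\langle x\rangle$ is normal in $G$. Comparing degrees, we see that $x$ is central. So all meridians of hyperplanes $K\notin\A_X$ are equal to $x$. If $H\in\A_X$, then $H$ is the only member of $\A_X$ containing $H\cap K$. By Lemma \ref{lem:elem}\eqref{e1}, the meridians of $H$ are equal to $x$ as well.
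\end{proof}

For a line $L$ of an arrangement of rank $3$, let $b_L$ be the number of active points on $L$. Let $\mu_L$ be the number of other lines which meet $L$ at an inactive point.

\begin{lemma}
\label{lem:two}
If $\A$ has rank $3$ and $G\not\cong\Z$, then $b_L\ge2$ and $(b_L,\mu_L)\neq(2,0)$, for all $L\in\A$. Consequently, in any rank at least $3$, if $G\not\cong\Z$ then every hyperplane contains an active $2$-flat.
\end{lemma}

\begin{proof}
Suppose that all points on $L$ other than $X$ are inactive. Take $\Lambda$ parallel to $X$ and very close to an affine line in $L$. Its punctures cluster near these inactive points. Transporting a meridian of $L$ along paths to the clusters, we find that Lemma \ref{lem:fiber} applies, a contradiction.

If $(b_L,\mu_L)=(2,0)$, all lines pass through one of two points of $L$. Then $M_\A\cong\C^\times\times(\C\setminus A)\times(\C\setminus B)$, with $A$ and $B$ finite and non-empty. A meridian of the second factor and a meridian of the third form a standard system for a double point, so they have the same image. Again, Lemma \ref{lem:fiber} gives a contradiction. The last claim follows by taking a general section.
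\end{proof}

\subsection{A Lefschetz criterion}

We need Nori's weak Lefschetz theorem \cite{No} in the following form. Let $A$ be an effective divisor with connected support on a smooth projective surface $Y$, such that $\mathcal O_Y(A)|_A$ is ample. Let $N$ be a connected open neighborhood of $A$, and let $R\subsetneq Y$ be Zariski closed. Then the image of $\pi_1(N\setminus R)\to\pi_1(Y\setminus R)$ has finite index.

In fact, this index $e$ is $1$. Indeed, let $q\colon Y'\to Y$ be the associated branched cover. It has a section over $N$, which lifts $A$ to a divisor $A'$. The divisors $A'$ and $q^*A-A'$ are disjoint, with squares $A^2>0$ and $(e-1)A^2$. The Hodge index theorem on a resolution of $Y'$ gives $e=1$.

Now let $\A$ be an arrangement in $\C^3$ and let $S$ be a set of points of $\A$. Let $Y$ be the blow-up of $\PP^2$ at $S$, and let $D$ be the sum of the strict transforms of the lines. Note that
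\begin{equation}
\label{eq:square}
D^2=n^2-\sum_{X\in S}m_X^2 .
\end{equation}
For $N\subseteq Y$, we denote by $N^*$ the preimage of $N$ in $M_\A$.

\begin{lemma}
\label{lem:lef}
Let $G$ be any quotient of $\pi_1(M_\A)$, and let $k\ge1$. Assume that, for each point $X\notin S$, the subgroup $\langle x^k\rangle$ of $G$ is the same for all meridians $x$ in $\pi_1(M_{\A_X})$. Let $C$ be a connected component of $D$.
\begin{enumerate}
\item\label{l1} There is a subgroup $Z\subseteq G$ such that every line of $C$ has a meridian $x$ with $Z=\langle x^k\rangle$. It is normalized by the image of $\pi_1(N^*)$, for a small regular neighborhood $N$ of $C$.
\item\label{l2} If $C^2>0$, then $Z$ is normal in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $N$ as a union of small balls around the intersection points of $C$ with itself and with the exceptional curves, and of tubes around the remaining parts of the lines. Over each piece, the $k$-th power of a local meridian of a line generates a subgroup which is independent of the choice of that meridian. This is our assumption at the points outside $S$. On the other pieces, there is only one local meridian. These subgroups agree on overlaps. Hence they are preserved by transport along paths in the connected set $N^*$, which proves Part \eqref{l1}.

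If $C^2>0$, the intersection matrix of the components of $C$ has a positive eigenvalue. By the Perron--Frobenius theorem, $C$ supports a divisor with positive coefficients which has positive degree on each component. By the discussion above, $\pi_1(N^*)\to\pi_1(M_\A)$ is onto.
\end{proof}

If $G$ is graded, an element normalizing $\langle x^k\rangle$ commutes with $x^k$. In that case, Part \eqref{l2} says that all meridians of all lines of $C$ have the same $k$-th power.

\section{Arrangements of rank at least five}
\label{sec:five}

In this section we prove Theorem \ref{thm:b}. Throughout, $G$ is a graded quotient of $\Gamma(\A)$. We first show that in rank $5$ all active $2$-flats have multiplicity $3$. We then estimate a certain sum over the active $3$-flats in two incompatible ways.

\subsection{Lines in three directions}

\begin{lemma}
\label{lem:three}
Let $\A$ have rank $4$, and let $X$ be an active $2$-flat containing at most three $3$-flats. Then $m_X=3$.
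\end{lemma}

\begin{proof}
We may assume that $\A$ is essential. A general affine plane parallel to $X$ misses the hyperplanes of $\A_X$ and all $3$-flats. The other hyperplanes cut it in distinct lines, whose directions are the $3$-flats contained in $X$. In suitable coordinates, these lines are
\[
u=a\ \ (a\in A),\qquad v=b\ \ (b\in B),\qquad u+v=c\ \ (c\in C),
\]
with $A$ and $B$ non-empty. Multiply $u$ and $v$ by a common general scalar. Then $\re$ is injective on each of $A$, $B$, $C$, and $\re(a+b-c)=0$ only if $a+b=c$. List $A=\{a_1,\dots,a_r\}$ by decreasing real part. Let $P$ be the direction of the first family, so that $r=m_P-m_X$.

A large disc in the line $v=v_0$, with $|v_0|$ much larger still, gives a homomorphism $\pi_1(\C\setminus A)\to G$. Up to conjugation it does not depend on $v_0$. After rescaling, the disc lies near a non-zero point of $P$, so this is the homomorphism considered in Lemma \ref{lem:fiber}, for $\A_P$ and $X$. Call $j\in\{1,\dots,r-1\}$ a {\em jump} if the meridians of $a_j$ and $a_{j+1}$, joined along the segment between them, have different images. Since $P$ is active, there is at least one jump. In particular $C\neq\emptyset$, for otherwise all these meridians would be equal, as in Lemma \ref{lem:elem}\eqref{e3}.

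Let $c\in C$ have the largest real part. The half-space $\Omega=\{\re(u+v)>\re c\}$ misses the third family. As base point we use the convex set $\Omega\cap\{\im u>\rho,\ \im v<-\rho\}$, for large $\rho$. Let $x_a$ be the meridian of $u=a$ reached from it by decreasing $\im u$. Let $y_b$ be the meridian of $v=b$ reached by increasing $\im v$. Let $w$ be the meridian of $u+v=c$ taken at the boundary of the base set. Then $j$ is a jump exactly when $x_{a_j}\ne x_{a_{j+1}}$. We claim that the following hold in $G$.
\begin{itemize}
\item[(i)] If $\re(a+b)>\re c$, then $x_a=y_b$.
\item[(ii)] If $c-a\notin B$, then $x_a=w$.
\item[(iii)] If $a+b=c$, then $x_a,y_b,w$ are all equal or pairwise distinct.
\end{itemize}

In case (i), the real quadrant $(a+\sqrt{-1}\,\R_{\ge0})\times(b-\sqrt{-1}\,\R_{\ge0})$ lies in $\Omega$ and meets only the lines $u=a$ and $v=b$. So $x_a,y_b$ form a standard system for the double point $(a,b)$.

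For (ii) and (iii), consider the line $u+v=c+\varepsilon$, with $\varepsilon>0$ small, and use $u$ as coordinate on it. Its punctures $a$ and $c+\varepsilon-b$ have distinct real parts. Along a vertical path coming down to $a$, the number $\re v$ is constant and does not belong to $\re B$. We may therefore slide the path in the direction of $\im v$, and it gives the meridian $x_a$. In the same way we obtain $y_b$. The meridian $w$ can be carried down these paths, until they reach a small ball around their end point. Thus $x_a,w$ form a standard system for a double point in case (ii). In case (iii), $x_a,y_b,w$ form one for a triple point. The three claims now follow from Lemma \ref{lem:elem}\eqref{e1}.

Suppose that $x_{a_j}\ne w$. Then $b=c-a_j$ lies in $B$, and $x_{a_j},y_b,w$ are pairwise distinct. By (i), we have $x_{a_i}=y_b$ for all $i<j$. Hence, for $i<j$, the element $x_{a_i}$ is independent of $i$, and it differs from both $w$ and $x_{a_j}$. If $j\ge3$, this gives $x_{a_1}=x_{a_2}\neq w$, while the same statement for the index $2$ gives $x_{a_1}\ne x_{a_2}$. So $j\le2$.

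It follows that the set of jumps is $\{1\}$ or $\{1,2\}$. Replacing $(u,v)$ by $(-u,-v)$ reverses the order of $A$, and shows that $r-1$ is a jump. Therefore $r\le3$.

Finally, apply Lemma \ref{lem:two} to $\A_P$. Each of the $m_X$ lines through $X$ has a second active point, which lies on at least two of the $r$ remaining lines. These $m_X$ points are distinct, so $m_X\le\binom r2\le3$. Since $X$ is active, $m_X=3$.
\end{proof}

\begin{corollary}
\label{cor:triple}
If $\A$ has rank $5$, every active $2$-flat $X$ has multiplicity $3$.
\end{corollary}

\begin{proof}
The restriction of $\A$ to $X$ has rank $3$. By a theorem of Hirzebruch \cite{Hi}, a complex line arrangement which is not a pencil has a double or a triple point. So there is a $4$-flat $W\subset X$ such that Lemma \ref{lem:three} applies to $\A_W$.
\end{proof}

\subsection{An inequality in rank three}

\begin{lemma}
\label{lem:neg}
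Let $\A$ have rank $3$. Assume that $G\not\cong\Z$ and that all active points are triple points. Then
\[
\sum_{L:\ \mu_L>0}(b_L-1-\mu_L)\ge0 .
\]
\end{lemma}

\begin{proof}
Blow up the active points. A connected component $C$ of $D$ has $C^2=\sum_{L\subset C}(1-b_L+\mu_L)$, and the lines with $\mu_L>0$ form a union of components. So it suffices to show that $C^2\le0$.

Suppose that $C^2>0$, and let $c$ be the number of lines in $C$. By Lemma \ref{lem:lef}, all their meridians are equal to one central element $x$. By Lemma \ref{lem:elem}\eqref{e1}, no two of these lines meet at an active point. Hence each has $\mu_L=c-1$ and $b_L=n'/2$, where $n'=n-c$. The inequality $C^2>0$ becomes $n'<2c$.

Let $\A'$ consist of the other $n'>0$ lines. The group $G'=G/\langle x\rangle$ is a quotient of $\pi_1(M_{\A'})$. A line $L\in\A'$ meets the lines of $C$ at $c$ distinct active points. Each of these lies on exactly one more line of $\A'$, which we call a {\em partner} of $L$. At such a point, \eqref{eq:rel} shows that the meridians of $L$ and of its partner map to mutually inverse elements $y,y^{-1}$ of $G'$, with $y^3=1$. Moreover $y\ne1$, because the point is active.

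Let $S'$ be the set of active points lying on no line of $C$. The hypothesis of Lemma \ref{lem:lef} holds for $\A'$, $G'$, $S'$ and $k=1$. A line $L\in\A'$ contains at most $(n'-c)/2$ points of $S'$. For the corresponding divisor $D'$, we get
\[
L\cdot D'\ge n'-\tfrac32(n'-c)=\tfrac12(3c-n')>0 .
\]
So all components of $D'$ have positive square, and every meridian of $\A'$ generates a normal subgroup of order $3$ in $G'$. Such subgroups commute with each other, so $G'$ is abelian.

Each line of $\A'$ therefore has a well-defined value in $G'$. A line with value $y$ has $c$ partners with value $y^{-1}\neq y$. Any of those has $c$ partners with value $y$. Thus $n'\ge2c$, a contradiction.
\end{proof}

Define
\begin{equation}
\label{eq:psi}
\psi(b,\mu)=\min_{0\le s\le b}\big(b^2-3b+2b\mu+2s^2-4\mu s\big).
\end{equation}
This equals $b^2-3b+2\mu(b-\mu)$ if $\mu\le b$, and $b(3b-3-2\mu)$ if $\mu\ge b$.

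\begin{prop}
\label{prop:lower}
Under the assumptions of Lemma \ref{lem:neg}, $\sum_{L\in\A}\psi(b_L,\mu_L)\ge0$.
\end{prop}

\begin{proof}
Fix $L$ and drop the subscripts. If $\mu=0$, then $b\ge3$ by Lemma \ref{lem:two}, so $\psi\ge0$. Since $n=2b+\mu+1$, the number $\zeta=b-1-\mu$ equals $3b-n$. By Lemma \ref{lem:neg}, it is enough to check that $\psi\ge(\frac n3+1)\zeta$ when $\mu>0$.

If $1\le\mu\le b-1$, then $0\le\zeta\le b-2$ and $\frac n3\le b$. Since $\mu(b-\mu)\ge b-1$, we get $\psi\ge(b+1)(b-2)\ge(\frac n3+1)\zeta$.

If $\mu\ge b$, then $\psi=b(b-1+2\zeta)$, and
\[
\psi-(\tfrac n3+1)\zeta=b(b-1)+(b-1)\zeta+\tfrac13\zeta^2\ge b(b-1)-\tfrac34(b-1)^2\ge0 .\qedhere
\]
\end{proof}

\subsection{An inequality in rank five}

For an active $3$-flat $P$ and $H\in\A_P$, let $b_{P,H}$ and $\mu_{P,H}$ be the numbers $b_H$ and $\mu_H$, computed in $\A_P$ for the group $G_P$.

\begin{prop}
\label{prop:upper}
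If $\A$ has rank $5$ and $G\not\cong\Z$, then
\[
\sum_{P\subset H}\psi(b_{P,H},\mu_{P,H})<0
\]
for every $H\in\A$, where $P$ runs through the active $3$-flats contained in $H$.
\end{prop}

\begin{proof}
We may assume that $\A$ is essential, so that $V=H^*$ has dimension $4$. Let $B$ be the set of active $2$-flats in $H$. It is non-empty, by Lemma \ref{lem:two}. Let $I$ be the set of hyperplanes $K\neq H$ such that $K\cap H$ is inactive. Each $i\in B\sqcup I$ defines a hyperplane of $H$, with an equation $v_i\in V$. For $i\in B$, the vector $v_i$ is proportional to no other $v_j$.

If $i\in B$ and $j\ne i$, the plane spanned by $v_i$ and $v_j$ corresponds to an active $3$-flat $P\subset H$. It contains $b_{P,H}$ vectors indexed by $B$ and $\mu_{P,H}$ vectors indexed by $I$. By Lemma \ref{lem:two}, all active $3$-flats in $H$ arise in this way.

We claim that a proper subspace $W\subset V$ contains at most half of the vectors indexed by $B$. Choose $v_j\notin W$, with $j\in I$ if possible. For each $i\in B$ with $v_i\in W$, the plane $\langle v_i,v_j\rangle$ meets $W$ only in $\C v_i$. If $j\in I$, this plane contains a second vector indexed by $B$, since $b_{P,H}\ge2$. If $j\in B$, all vectors indexed by $I$ lie in $W$, so $\mu_{P,H}=0$ and $b_{P,H}\ge3$. In both cases the plane contains some $v_{i'}\notin W$ with $i'\in B\setminus\{j\}$. These planes meet pairwise in $\C v_j$, so $i\mapsto i'$ is injective, and the claim follows.

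In particular $|B|\ge4$. So every subspace $W$ contains at most $\frac14|B|\dim W$ of the vectors indexed by $B$. This is the Hilbert--Mumford criterion for semistability of a configuration of points in $\PP(V)$; see \cite[Chapters 3--4]{MFK}. Hence the $SL(V)$-orbit of $\bigotimes_{i\in B}v_i$ stays away from $0$. In other words, for a fixed Hermitian norm, the function $g\mapsto\sum_{i\in B}\log\|gv_i\|$ is bounded below on $SL(V)$. Its gradient, for a right-invariant metric, thus takes arbitrarily small values. If $p_i$ denotes the orthogonal projection onto $\C\,gv_i$, this gradient is
\[
\sum_{i\in B}p_i-\tfrac14|B|\cdot\mathrm{id}.
\]

Put $\theta_{ij}=4\tr(p_ip_j)-1$, so that $\theta_{ii}=3$, and let
\[
\Theta=\sum_{i,j\in B,\ i\ne j}\theta_{ij}+2\sum_{i\in B,\ j\in I}\theta_{ij}.
\]
As the gradient tends to $0$, so does $\sum_{i\in B}\theta_{ij}$, for every $j$. Hence $\Theta$ tends to $-3|B|$.

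On the other hand, we may group the terms of $\Theta$ according to the plane spanned by $v_i$ and $v_j$. The lines in a Hermitian plane correspond to unit vectors $\xi\in\R^3$, in such a way that $\tr(p_ip_j)=\frac12(1+\xi_i\cdot\xi_j)$. Consider a plane with numbers $b,\mu$. Let $s$ and $s'$ be the sums of its vectors $\xi_i$ with $i\in B$ and with $i\in I$, respectively. Its contribution to $\Theta$ is
\[
b(b-1)+2(|s|^2-b)+2b\mu+4\,s\cdot s'.
\]
Since $|s|\le b$ and $|s'|\le\mu$, this is at least $\psi(b,\mu)$, by \eqref{eq:psi}. Therefore the sum in the statement is at most $-3|B|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:b}}

Suppose that $\Pi(\A)\neq1$. By Proposition \ref{prop:pi}, $G=\Gamma(\A)$ is not isomorphic to $\Z$. By Lemma \ref{lem:two}, there is an active $2$-flat, and hence an active $5$-flat $W$. Replacing $\A$ and $G$ by $\A_W$ and $G_W$, we may assume that the rank is $5$.

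Consider the sum of the numbers $\psi(b_{P,H},\mu_{P,H})$ over all pairs $P\subset H$, where $P$ is an active $3$-flat and $H\in\A$. By Corollary \ref{cor:triple} and Proposition \ref{prop:lower}, the terms with a given $P$ have non-negative sum. By Proposition \ref{prop:upper}, the terms with a given $H$ have negative sum. This is a contradiction. \qed

\section{Complex reflection arrangements}
\label{sec:refl}

By Theorem \ref{thm:b} and Lemma \ref{lem:elem}\eqref{e3}, it is enough to prove Theorem \ref{thm:c} for irreducible arrangements of rank $3$ and $4$. These are $\A(m,m,l)$ and $\A(m,1,l)$ for $m\ge2$ and $l=3,4$, the braid arrangement $\A(1,1,5)$, and $\A(G_{23}),\dots,\A(G_{32})$. The essentialization of $\A(1,1,4)$ is $\A(2,2,3)$. The data we use on the flats of exceptional arrangements are in \cite[Appendix C]{OT}. From now on, $G=\Gamma(\A)$.

\subsection{Pencils}

The next result applies to pencils coming from multinets, in the sense of Falk and Yuzvinsky \cite{FY}. The congruence on the weights is the one used in \cite{MPP}.

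Let $\A=\A_1\sqcup\dots\sqcup\A_k$ be a partition with $k\ge3$ non-empty blocks, and let $\ell_H$ be an equation of $H$. Suppose that there are positive integers $w_H\equiv1\pmod k$ such that the polynomials $Q_i=\prod_{H\in\A_i}\ell_H^{w_H}$ have the same degree and span a pencil. A {\em base flat} is a $2$-flat on which all the $Q_i$ vanish.

\begin{prop}
\label{prop:pencil}
Let $\A$ have rank at least $3$. Assume that every active $2$-flat is a base flat, and that some base flat $X$ lies on exactly $k$ hyperplanes, all of weight $1$. Then $\Gamma(\A_X)\to\Gamma(\A)$ is an isomorphism. Hence $\Pi(\A)$ is the fundamental group of a smooth plane curve of degree $k$.
\end{prop}

\begin{proof}
To prove surjectivity we pass to a general $3$-dimensional section, keeping the group $G$. At a base point, the leading forms of the $Q_i$ are pairwise coprime. Since any three of the $Q_i$ are dependent, these forms have the same degree. So the pencil defines a morphism $Y\to\PP^1$ on the blow-up of the base points, and the strict transform $D_i$ of $\A_i$ is the support of a fiber. The exceptional curve over $X$ is a section, so all fibers are connected.

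The map $M_\A\to\PP^1$ is a fiber bundle over a Zariski open set. Let $K\subseteq G$ be the image of the fundamental group of its general fiber. This is a normal subgroup. Since $Q_1,Q_2$ are local coordinates transverse to $X$, we have $G=K\cdot G_X$.

A general fiber may be taken arbitrarily close to $D_i$. By Lemma \ref{lem:lef}\eqref{l1}, all meridians of lines in $\A_i$ are conjugate in $G$, and $K$ commutes with one of them. The centralizer of $K$ is normal, so it contains all meridians, and $K$ is central. Thus $G_X$ is normal. It contains a meridian from each block, so $G_X=G$.

For injectivity, write $Q_i=\lambda_i(Q_1,Q_2)$ with $\lambda_i$ linear, and $\prod Q_i=fg^k$. Then $(Q_1:Q_2:g)$ is a non-constant map from $F_\A$ to the smooth plane curve $C=\{\prod\lambda_i(u,v)=w^k\}$. So the composite $\Pi(\A_X)\twoheadrightarrow\Pi(\A)\to\pi_1(C)$ has image of finite index. The group $\Pi(\A_X)$ is also the fundamental group of a smooth plane curve of degree $k$.

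An endomorphism of $\pi_1(C)$ with image of finite index is injective. This is clear in genus $1$. In higher genus, proper subgroups of finite index have larger first Betti number, so the endomorphism is onto, and surface groups are Hopfian.
\end{proof}

\subsection{The non-exceptional families}
\label{ss:fam}

We treat all of them here, except for $\A(3k,3k,3)$.

{\bf Case} $\A(m,1,3)$. If $m\not\equiv1\pmod3$, then $m+2$ is prime to $n=3m+3$. The points on the line $z_1=0$ have multiplicity $2$ or $m+2$, so they are inactive. Hence $\Pi=1$, by Lemma \ref{lem:two}.

If $m\equiv1\pmod 3$, take $Q_1=z_1^m(z_2^m-z_3^m)$ and its cyclic permutations. The points outside the base locus are double points. Proposition \ref{prop:pencil} applies with $X=(1:1:1)$, and gives $\Pi=\Z^2$.

{\bf Case} $\A(m,m,3)$. Let $S$ consist of the three coordinate points. All other points are triple points, $D$ is connected, and $D^2=6m^2$ by \eqref{eq:square}. By Lemma \ref{lem:lef} with $k=3$,
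\begin{equation}
\label{eq:cube}
\text{all meridians have the same cube in $\Gamma(\A(m,m,3))$.}
\end{equation}
If $3\nmid m$, it follows from \eqref{eq:rel} that the coordinate points are inactive. Proposition \ref{prop:pencil}, for $Q_1=z_2^m-z_3^m$ and its cyclic permutations, gives $\Pi=\Z^2$.

{\bf Case} $\A(m,m,4)$. Take the three polynomials $(z_i^m-z_j^m)(z_r^m-z_s^m)$ with $\{i,j,r,s\}=\{1,2,3,4\}$. A $2$-flat which is not a base flat either has multiplicity $2$ or is of the form $z_i=z_j=0$. In the second case, its intersection $P$ with $z_r=z_s$ has reducible $\A_P$, so it is inactive. Proposition \ref{prop:pencil} gives $\Pi=\Z^2$.

{\bf Cases} $\A(m,1,4)$ and $\A(1,1,5)$. Every $2$-flat of multiplicity at least $3$ contains a $3$-flat $P$ with $\A_P$ reducible. To see this, cut $z_i=z_j=0$ with $z_r=z_s$, and cut a flat involving three coordinates with the hyperplane involving only the remaining ones. So all $2$-flats are inactive, and $\Pi=1$.

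\subsection{The nilpotent case}

Let $\A=\A(m,m,3)$ with $m=3k$. By \eqref{eq:cube} and Proposition \ref{prop:pi}, we may replace $F_\A$ by its quotient by the group of $m$-th roots of unity. We identify this quotient birationally with an abelian cover of a product of curves, and then compute as in \cite{BCGP}. See \cite{Ag} for a related description of these arrangements by means of products of Fermat curves.

Consider the tori $T=(\C^\times)^3/\C^\times$ and $T'=\{p\in(\C^\times)^3: p_1p_2p_3=1\}$, and the isogeny
\[
\iota\colon T\to T',\qquad \iota(z)=(z_1^m,z_2^m,z_3^m)/(z_1z_2z_3)^k .
\]
The curve $E=\{p_1+p_2+p_3=0\}\subset T'$ is an elliptic curve with three punctures. Put
\[
U'=\{(p,p',z)\in E\times E\times T:\ p'=\iota(z)p\}.
\]
This is an unramified abelian cover of $E\times E$.

Let $p(z)=(z_2^m-z_3^m,\,z_3^m-z_1^m,\,z_1^m-z_2^m)$, and take for $f$ the product of these three polynomials. Then $z\mapsto(p(z),\iota(z)p(z),z)$ maps $F_\A\cap(\C^\times)^3$ to $U'$. Conversely, take a point of $U'$ where the $z_i^m$ are not all equal. The equations $\sum p_i=\sum z_i^mp_i=0$ show that $p$ is proportional to $p(z)$. So $z$ has a representative with $p=p(z)$, unique up to $m$-th roots of unity. Such points are dense in $U'$. Hence $U'$ is connected and $\Pi(\A)=\pi_1(\overline{U'})$.

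We have $\pi_1(T')=\Lambda=\{e\in\Z^3:\sum e_i=0\}$. The vectors $\lambda_1=(2,-1,-1)$, $\lambda_2=(-1,2,-1)$, $\lambda_3=(-1,-1,2)$ have sum zero. They span a sublattice $\Lambda'$ of index $3$, and $\iota_*\pi_1(T)=k\Lambda'$. Write
\[
\pi=\pi_1(E)=\langle a,b,\gamma_1,\gamma_2,\gamma_3\mid[a,b]=\gamma_1\gamma_2\gamma_3\rangle,
\]
where $\gamma_i$ is a loop around the puncture at which $p_i\to0$. The natural map $\theta\colon\pi\to\Lambda/k\Lambda'$ sends $\gamma_i$ to $\lambda_i$. It is onto, because $U'$ is connected. The group $\pi_1(U')$ consists of the pairs $(g,g')\in\pi\times\pi$ with $\theta(g)=\theta(g')$.

For $i\neq j$, the pair $(\gamma_i^r,\gamma_j^s)$ lies in $\pi_1(U')$ exactly when $k$ divides $r$ and $s$. For $i=j$, the condition is $r\equiv s\pmod k$. Let $N$ be the quotient of $\pi\times\pi$ by the normal closure of the elements $(\gamma_i,\gamma_i)$ and $(\gamma_i^k,1)$. By Lemma \ref{lem:fill}, $\Pi(\A)$ is the kernel of the map $N\to\Lambda/k\Lambda'$ given by $\theta(g)-\theta(g')$.

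In $N$, the elements $(\gamma_i,1)=(1,\gamma_i^{-1})$ are central. Let $\delta$ be their product, and use primes for the generators of the second factor. The presentation shows that $N$ is a central extension of $\Z^4$ by $(\Z/k\Z)^3$. In it, $[a,b]=\delta$ and $[a',b']=\delta^{-1}$, while $a,b$ commute with $a',b'$.

The subgroup $\Pi(\A)$ meets $(\Z/k\Z)^3$ in $\langle\delta\rangle\cong\Z/k\Z$. Its image in $\Z^4$ is the kernel of the induced map to $\Lambda/\Lambda'\cong\Z/3\Z$. After the same symplectic change of basis in both factors, we may assume that $b$ maps to $0$ there, and $a$ to a generator. The kernel then has the basis
\[
a_1=a+a',\qquad b_1=b,\qquad a_2=b+b',\qquad b_2=3a' .
\]
Lifts of these elements satisfy $[a_1,b_1]=\delta$ and $[a_2,b_2]=\delta^3$, and the other pairs commute. This proves Theorem \ref{thm:c}\eqref{c3}.

\subsection{Exceptional arrangements of rank three}

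The Hessian arrangement is the union of the four triangles in the Hesse pencil. Its points outside the base locus are double points. So Proposition \ref{prop:pencil}, with $k=4$, proves Theorem \ref{thm:c}\eqref{c1}.

For the other groups, the numbers $t_r$ of points of multiplicity $r$ are as follows.
\[
\begin{array}{c|c|cccc}
 & n & t_2&t_3&t_4&t_5\\ \hline
G_{23}&15&15&10&0&6\\
G_{24}&21&0&28&21&0\\
G_{26}&21&36&0&9&12\\
G_{27}&45&0&120&45&36
\end{array}
\]
For $G_{26}$, all points are inactive by Lemma \ref{lem:elem}\eqref{e2}, so $\Pi=1$.

The remaining three groups act transitively on the lines. If $S$ is invariant and $D^2>0$, all components of $D$ have positive square. By the Hodge index theorem, $D$ is then connected.

For $G_{24}$ and $G_{27}$, the quadruple points are inactive. Let $S$ be the set of all other points. Then $D^2=189$ and $D^2=45$, respectively, and Lemma \ref{lem:lef} with $k=1$ gives $\Pi=1$.

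For $G_{23}$, we apply Lemma \ref{lem:lef} twice. With $k=3$ and $S$ the set of quintuple points, we have $D^2=75$. With $k=5$ and $S$ the set of triple points, we have $D^2=135$. So all meridians have the same cube and the same fifth power, and $\Pi=1$.

\subsection{Exceptional arrangements of rank four}

A $2$-flat is inactive as soon as it contains a $3$-flat $P$ with $\Pi(\A_P)=1$. By Lemma \ref{lem:two}, it suffices to show that the $2$-flats of multiplicity at least $3$ are inactive.

{\bf Cases} $G_{28}=F_4$, $G_{30}=H_4$ and $G_{32}$. Each such flat contains a $3$-flat $P$ for which $\A_P$ is, respectively, $\A(2,1,3)$, $\A(G_{23})$, or reducible.

{\bf Case} $G_{29}$. Here $n=40$, so the flats of multiplicity $3$ are inactive. The irreducible arrangements $\A_P$ are $\A(2,2,3)$, $\A(2,1,3)$ and $\A(4,4,3)$. In each of them, the line $z_1=z_2$ has at most one point of multiplicity greater than $3$. By Lemma \ref{lem:two}, all $3$-flats are inactive, and so are all $2$-flats.

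{\bf Case} $G_{31}$. The $2$-flats of multiplicity $3$ form one orbit, and they contain flats of type $A_1\times A_2$. Hence they are inactive. The irreducible arrangements $\A_P$ are $\A(2,2,3)$ and $\A(4,1,3)$, and we conclude as for $G_{29}$.

This completes the proof of Theorem \ref{thm:c}.

\subsection{Proof of Theorem \ref{thm:a}}

We determine the $\Z[t]$-module $\overline H=H_1(\oF_\A,\Z)$. By Theorems \ref{thm:b} and \ref{thm:c}, it vanishes outside the three cases listed in Theorem \ref{thm:c}.

In cases \eqref{c1} and \eqref{c2}, Proposition \ref{prop:pencil} gives
\[
\Gamma(\A)=\langle x_1,\dots,x_k\mid x_1\cdots x_k=x_1^k=\dots=x_k^k\rangle,
\]
with $k=4$ and $k=3$, respectively. So $\overline H$ is generated by the classes $y_i$ of $x_ix_1^{-1}$, for $2\le i\le k$. The relations are $(1+t+\dots+t^{k-1})y_i=0$ and $\sum t^{i-1}y_i=0$. Thus $\overline H$ is $(\Z[t]/\Phi_2\Phi_4)^2$ in the first case, and $\Z[t]/\Phi_3$ in the second.

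In case \eqref{c3}, $\overline H\cong\Z^4$. We have $t^3=1$ by \eqref{eq:cube}, and $t-1$ is injective by the proof of Proposition \ref{prop:hom}. So $\overline H$ is a torsion-free module over the principal ideal domain $\Z[t]/\Phi_3$, and $\overline H\cong(\Z[t]/\Phi_3)^2$.

The quotients of $\Z[t]/\Phi_3$ and $\Z[t]/\Phi_2\Phi_4$ by $t-1$ are $\Z/3\Z$ and $\Z/4\Z$. By Proposition \ref{prop:hom}\eqref{h1}, we get in all cases $\beta_p(\A)=0$ for $p>3$, and
\[
\overline H\cong(\Z[t]/\Phi_3)^{\beta_3(\A)}\oplus(\Z[t]/\Phi_2\Phi_4)^{\beta_2(\A)} .
\]
This group is torsion-free, so the first map in Proposition \ref{prop:hom}\eqref{h2} is injective. \qed

\end{document}
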